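\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}(1,1/2)}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Lipschitz free boundaries in the parabolic Bernoulli problem]
{Lipschitz free boundaries in the parabolic Bernoulli problem and the caloric Poisson kernel}
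\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider weak solutions of the problem $u_t=\Delta u$ in $\Omega$, $u=0$ and
$|\nabla u|=h$ on $\partial\Omega$. We prove that if the time slices of $\partial\Omega$
are uniformly Lipschitz graphs which move continuously, and $h$ is smooth and positive,
then $\partial\Omega$ is smooth in space and time. We also show that half-space solutions
are the only global solutions whose free boundary is a $\Lip$ graph. In two or more space
dimensions, earlier results required flatness, smallness, or Lipschitz continuity in time.
As a consequence, a $\Lip$ graph domain is smooth if its caloric Poisson kernel is smooth
and positive, and is a vanishing chord arc domain if the logarithm of the kernel is in VMO.
\end{abstract}

\maketitle

\section{Introduction}

The parabolic Bernoulli problem
\begin{equation}\label{eq:P}
\left\{
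\begin{aligned}
u_t&=\Delta u &&\text{in }\Omega=\{u>0\}\subset\R^n\times\R\\
u&=0 &&\text{on }\partial\Omega\\
|\nabla u|&=h &&\text{on }\partial\Omega
\end{aligned}
\right.
\end{equation}
appears in two different subjects. For $h\equiv1$ it describes premixed flames in the limit
of high activation energy \cite{CV95}. After reversing time, it is also the problem solved
by the Green function of a time-varying domain, and then $h$ is the density of caloric
measure. In both settings one asks how much regularity the second boundary condition forces
on $\partial\Omega$.

For the Laplacian there are two classical answers. Alt and Caffarelli \cite{AC81} proved
that flat free boundaries are smooth; see Jerison \cite{Jer90} and Kenig and Toro
\cite{KT03} for the counterparts concerning harmonic measure. Caffarelli \cite{Caf87}
proved, for viscosity solutions, that flatness is unnecessary when the free boundary is a
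Lipschitz graph. The Green function, however, only satisfies the boundary condition in the
sense of distributions. This gap was closed recently by Domingo-Pasarin and Ros-Oton
\cite{DR26}. Their key observation is that, in a Lipschitz domain, the distributional
equation implies linear growth and a stationarity identity, and that a blow-up argument
then turns weak solutions into viscosity solutions.

The first answer has been extended to \eqref{eq:P}. Andersson and Weiss \cite{AW09} proved
the regularity of flat free boundaries for solutions in the sense of domain variations. The
problem for caloric measure was introduced by Hofmann, Lewis and Nystr\"om \cite{HLN04} and
studied in graph domains by Nystr\"om \cite{Nys06,Nys12}. Engelstein \cite{Eng17a} solved it
for domains which are sufficiently Reifenberg flat and parabolic uniformly rectifiable.

Less is known about the second. The parabolic counterpart of a Lipschitz graph is a $\Lip$
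graph, since this class is invariant under the scaling of \eqref{eq:P}. Fornari \cite{For99}
and Backing \cite{Bac15}, using the methods of \cite{ACS96}, treated viscosity solutions
(also with two phases) whose free boundary is Lipschitz in space \emph{and in time}. That
hypothesis makes every blow-up of the free boundary independent of time. For caloric
measure, flatness has been removed in one space dimension, by Nystr\"om for graphs and by
Engelstein in general. As recalled in \cite[Section 3]{Eng17b}, the results in higher
dimensions assume flatness or smallness. To our knowledge it has remained open, for every
$n\ge2$, whether a $\Lip$ graph domain with constant Poisson kernel is a half-space, and
whether one with smooth positive Poisson kernel is smooth. In this paper we answer both
questions affirmatively.

\subsection{Main results}

Let $n\ge2$. We write $x=(x',x_n)$ and $z=(x',t)$; the symbols $\nabla$, $D^2$, $\Delta$
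refer to space variables only. Given a continuous function $\psi(x',t)$, Lipschitz in $x'$
uniformly in $t$, we set
\[
\Omega=\{x_n>\psi(x',t)\},\qquad \Gamma=\partial\Omega,\qquad
d\sigma=\sqrt{1+|\nabla'\psi|^2}\,dx'\,dt\ \text{ on }\Gamma .
\]
We say that $\psi$ is $\Lip$ with constant $L\ge1$ if
\[
|\psi(x',t)-\psi(y',s)|\le L\big(|x'-y'|+|t-s|^{1/2}\big).
\]
Let $U\subset\R^{n+1}$ be open. Functions on $\Gamma\cap U$ are regarded as functions of
$z$, defined on the projection $U'$ of $\Gamma\cap U$. Given a positive
$h\in L^1_\loc(U')$, a \emph{weak solution} of \eqref{eq:P} in $U$ is a function
$u\in C(U)$, positive in $\Omega\cap U$ and zero in $U\setminus\Omega$, such that
\begin{equation}\label{eq:weak}
\int u\,(\Delta\eta+\eta_t)\,dx\,dt=\int_\Gamma h\eta\,d\sigma
\qquad\text{for all }\eta\in C_c^\infty(U).
\end{equation}
Viscosity solutions are defined in Section \ref{sec:basic}. We denote by $C^{k,\alpha}$,
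with $k\ge0$ and $0<\alpha<1$, the parabolic H\"older space of order $k+\alpha$ in space and
$(k+\alpha)/2$ in time.

\begin{theorem}\label{thm:1}
Let $\psi$ be continuous, and Lipschitz in $x'$ uniformly in $t$. Let $u$ be a weak solution
of \eqref{eq:P} in $U$, with $h\in C^{k,\alpha}_\loc(U')$ and $h>0$. Then
$\psi\in C^{k+1,\alpha}_\loc(U')$, and \eqref{eq:P} holds in the classical sense. In
particular, $\psi$ is $C^\infty$ if $h$ is.

The same conclusion holds for viscosity solutions, provided $\psi$ is $\Lip$.
\end{theorem}

Applying the theorem repeatedly, one may equally assume that $h$ is the restriction to
$\Gamma$ of a positive function in $C^{k,\alpha}_\loc(U)$. The proof rests on the
classification of global solutions.

\begin{theorem}\label{thm:2}
Let $\psi$ be $\Lip$, with any constant. Assume that, in $U=\R^{n+1}$, the function $u$ is
\begin{enumerate}[label=\textup{(\alph*)}]
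\item a weak solution with $h\equiv1$, or
\item a weak solution with $h\ge1$ and $|\nabla u|\le1$, or
\item a viscosity solution with $h\equiv1$.
\end{enumerate}
Then $u(x,t)=(\nu\cdot x+b)_+$ for some unit vector $\nu$ and some $b\in\R$.
\end{theorem}

Condition (b) is the one under which flat solutions are classified in
\cite[Theorem 1.10]{Eng17a}.

\begin{remark}
The travelling waves $c^{-1}(1-e^{-c(x_n-ct)})_+$, $c>0$, show that Theorem \ref{thm:2} fails
without the global $1/2$-H\"older bound in time. The cone of \cite[2.7]{AC81} shows that for
$n\ge3$ the graph hypothesis cannot be dropped from either theorem. We do not address the
question, raised in \cite{Eng17a,Eng17b}, of what happens for domains which are not graphs
when $n=2$.
\end{remark}

\subsection{Caloric measure}

For $z=(x',t)$ let $Q_r(z)=\{(y',s):\max_i|y_i-x_i|<r,\ |s-t|<r^2\}$. A function belongs to
$\mathrm{VMO}_\loc(U')$ if its mean oscillation on $Q_r(z)$ tends to zero with $r$, locally
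uniformly in $z\in U'$. We also set
\[
\beta(z,r)^2=\inf_\ell\fint_{Q_r(z)}\frac{|\psi-\ell|^2}{r^2},
\]
where, here and in the next statement, $\ell$ ranges over affine functions of $x'$ alone.

\begin{theorem}\label{thm:3}
Let $\psi$ be $\Lip$, and let $\omega$ be the caloric measure of $\Omega$ with pole at
$(x_0,t_0)\in\Omega$. Assume that $d\omega=h\,d\sigma$, with $h>0$, over an open set
$U'\subset\{t<t_0\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $h\in C^{k,\alpha}_\loc(U')$, then $\psi\in C^{k+1,\alpha}_\loc(U')$.
\item If $\log h\in\mathrm{VMO}_\loc(U')$, then $\nabla'\psi\in\mathrm{VMO}_\loc(U')$ and,
as $r\to0$,
\begin{equation}\label{eq:vca}
\frac1r\inf_\ell\sup_{Q_r(z)}|\psi-\ell|\to0,\qquad
\fint_{Q_r(z)}\int_0^r\beta(\tilde z,s)^2\,\frac{ds}{s}\,d\tilde z\to0,
\end{equation}
locally uniformly in $z\in U'$.
\end{enumerate}
\end{theorem}

In the language of \cite{HLN04,Eng17a}, \eqref{eq:vca} says that $\Omega$ is locally a
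vanishing chord arc domain. Thus, for graphs, the conclusions of \cite{Eng17a} for VMO,
H\"older and smooth kernels hold locally and with no flatness assumption. We do not assume
parabolic uniform rectifiability either. Bortz, Hofmann, Martell and Nystr\"om \cite{BHMN25}
proved that this property is equivalent to $\omega\in A_\infty(\sigma)$, and (ii) can be
read as the version of their implication with vanishing constants.

\subsection{Strategy of the proof}

We follow the plan of \cite{DR26}: derive linear growth from the distributional equation,
obtain an identity that survives blow-up, and pass to viscosity solutions. Two steps of
that plan need a replacement.

The first is stationarity. The inner variation formula for \eqref{eq:P} contains the term
$u_t\nabla u$, and $u_t$ is not known to be integrable up to a $\Lip$ boundary. We use
instead an identity which is cubic in $u$, and in which $u_t$ is always multiplied by $u$.
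It is a pointwise form of the integration by parts used in \cite{LN07,BHMN25} to bound
square functions. We compute its boundary term exactly. The interior term has a sign, so
the identity leaves an inequality in the limit, and this inequality implies $|\nabla v|\le1$
for every blow-up limit $v$. The opposite bound comes from the lower semicontinuity of
area. As in \cite{KT03}, the centers of the blow-ups are allowed to move.

The second is the classification of the limits, which may depend on time. We use no
monotonicity formula. We prove that the functions
$\tau\cdot\nabla v-\frac12(1+|\nabla v|^2)$, $\tau\in\R^n$, satisfy a strong minimum
principle which is uniform up to the free boundary. Carrying an interior gain to the free
boundary is the idea of \cite{Caf87}, and combining a directional derivative with
$|\nabla v|^2$ goes back to \cite{LSU68}. We implement this by doubling variables
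\cite{CIL92}, with a penalization for which neither point can reach the free boundary.

Once blow-ups are known to be flat, we conclude with the hodograph transform \cite{KN77} and
a compactness argument modelled on that of De Silva \cite{DeS11}. Apart from standard real
analysis, the proofs use only classical linear parabolic theory, for which we refer to
\cite{LSU68,Lie96}.

\subsection{Organization of the paper}

Section \ref{sec:basic} contains the growth estimates and their consequences. In Section
\ref{sec:blow} we show that blow-up limits are viscosity solutions, and in Section
\ref{sec:global} we classify them, proving Theorem \ref{thm:2}. Theorem \ref{thm:1} is
proved in Section \ref{sec:proof}, and Theorem \ref{thm:3} in Section \ref{sec:appl}.

\section{Notions of solution and first estimates}\label{sec:basic}

Except in Lemma \ref{lem:time}, $\psi$ is $\Lip$ with constant $L$, and $\psi(0)=0$. We write
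$d=x_n-\psi(x',t)$, which in $\Omega$ is comparable to the parabolic distance to $\Gamma$,
and
\[
f(z;y)=f(x',\psi(z)+y,t),\qquad
C_r(z_0)=\{(x,t):(x',t)\in Q_r(z_0),\ |x_n-\psi(z_0)|<2nLr\}.
\]
Note that $|\psi-\psi(z_0)|\le nLr$ in $Q_r(z_0)$. The center is omitted when it is the
origin. The inward unit normal to the time slices of $\Omega$ is denoted by $\nu(z)$, so that
$d\sigma=dz/\nu_n$.

Every point of $\Omega$ can be joined to any later point of $\Omega$ by a path in $\Omega$
along which time increases. Hence the strong maximum principle propagates information from
a point of $\Omega$ to all earlier ones.

\begin{definition}\label{def:visc}
Let $h$ be continuous and positive, and let $u\in C(U)$ be positive and caloric in
$\Omega\cap U$ and zero elsewhere. We call $u$ a \emph{viscosity solution} if the following
holds for every $X_0=(x_0,t_0)\in\Gamma\cap U$, every $N=B_r(x_0)\times(t_0-r^2,t_0]\subset U$
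and every smooth $\varphi$ with $\varphi(X_0)=0$:
\begin{enumerate}[label=(V\arabic*)]
\item if $\varphi\le u$ in $N$, then $|\nabla\varphi(X_0)|\le h(X_0)$;
\item if $\varphi\ge u$ in $\overline\Omega\cap N$, then $|\nabla\varphi(X_0)|\ge h(X_0)$.
\end{enumerate}
\end{definition}

Set $m(z,r)=\exp\fint_{Q_r(z)}\log h$. We say that $h$ is \emph{$M$-admissible} in a cube $Q$
if, whenever $Q_s(\tilde z)\subset Q_r(z)\subset Q$,
\begin{equation}\label{eq:adm}
\fint_{Q_r(z)}\Big(\frac{h}{m(z,r)}\Big)^{\pm10}\le M,\qquad
\Big(\frac{m(\tilde z,s)}{m(z,r)}\Big)^{\pm1}\le M\Big(\frac rs\Big)^{1/2}.
\end{equation}
This holds if $\log h$ is bounded. By the John--Nirenberg inequality it also holds, with
$M=M(n)$, if the BMO norm of $\log h$ in $Q$ is smaller than a dimensional constant.

\begin{lemma}\label{lem:growth}
Let $u$ be a weak solution in $C_1$ with $h$ $M$-admissible in $Q_1$, or a viscosity solution
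with $M^{-1}\le h\le M$. There are $r_0,c,C>0$, depending only on $n,L,M$, such that for
$z\in Q_{1/2}$ and $0<y<r_0$
\begin{equation}\label{eq:growth}
c\,y\,m(z,y)\le u(z;y)\le C\,y\,m(z,y).
\end{equation}
Moreover, $|D^ju(z;y)|\le C_j\,y^{1-j}m(z,y)$ for every $j\ge1$.
\end{lemma}

\begin{proof}
We first show that, for $z\in Q_{3/4}$ and $r$ small,
\begin{equation}\label{eq:sup}
c\,r\,m(z,r)\le\sup_{C_r(z)}u\le C\,r\,m(z,r).
\end{equation}

\step{Step 1: weak solutions.}
Let $\mu=h\sigma$. By \eqref{eq:adm} and Jensen's inequality, $\mu(C_s(z))$ is comparable to
$s^{n+1}m(z,s)$. Testing \eqref{eq:weak} with a cutoff function gives
$\mu(C_{r/2}(z))\le Cr^n\sup_{C_r(z)}u$, which is the lower bound.

Let $H$ be the caloric function in $C_{2r}(z)$ which agrees with $u$ on the parabolic
boundary. Then $H-u\ge0$ is the Green potential of $\mu$. Let $Z$ be the point of $\Gamma$
over $z^+=(x',t+2r^2)$. We have $u(Z)=0$, and the heat kernel is at most $Cs^{-n}$ at
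parabolic distance $s$ from its pole. Therefore
\[
H(Z)\le C\sum_{j\ge-2}(2^{-j}r)^{-n}\mu\big(C_{2^{-j}r}(z^+)\big)
\le Cr\,m(z,r)\sum_{j\ge-2}2^{-j/2}.
\]
By Harnack's inequality, $u\le H\le CH(Z)$ in $C_r(z)$.

\step{Step 2: viscosity solutions.}
Rescale so that $z=0$ and $r=1$, and put $\varrho=1/(10L)$, $T=\varrho^2$. For $|t|\le2T$, the
ball $\overline B_{2\varrho}(e_n)$ lies in $\Omega$, and $\overline B_{2\varrho}(-e_n)$ does not
meet $\overline\Omega$. For $0\le t\le T$ let
\[
\xi_\pm(t)=\pm(1-2t/T)e_n,\qquad W_\pm=e^{-\lambda|x-\xi_\pm(t)|^2}-e^{-\lambda\varrho^2}.
\]
For $\lambda$ large, $W_\pm$ is strictly subcaloric where $\varrho/2\le|x-\xi_\pm|\le2\varrho$.
For $\lambda'$ large, $e^{-\lambda't}W_+$ is then strictly subcaloric where
$|x-\xi_+|\le\varrho$.

By Harnack's inequality, $V=c\,u(e_n,0)e^{-\lambda't}W_+$ is smaller than $u(x,t+T)$ on
$\overline B_\varrho(\xi_+(t))$ when $t=0$. This fails when $t=T$. The first contact point
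cannot lie in $\Omega$, so it lies on $\Gamma$ and on the boundary of the ball. Then (V1)
gives $u(e_n,0)\le C$. As this holds at all points and small scales, the upper bound follows.

Now let $S=\sup_{C_1}u$ and $V=-CSW_-$, with $C$ such that $V>S$ where $|x-\xi_-|=2\varrho$.
The inequality $u<V$ on $\overline\Omega\cap\{|x-\xi_-|\le2\varrho\}$ is vacuous for $t=0$ and
false for $t=T$. The first contact point is not on the outer sphere. It is not in $\Omega$,
because $V$ is strictly supercaloric where it is positive. So it lies on $\Gamma$, and (V2)
gives $S\ge c$.

\step{Step 3.}
The upper bound in \eqref{eq:growth} follows from \eqref{eq:sup}, and interior estimates
give the bounds on $D^ju$. By \eqref{eq:sup} there is also a point $Y\in C_y((x',t-2y^2))$
with $u(Y)\ge c\,y\,m(z,y)$. The upper bound and \eqref{eq:adm} give
$u(Y)\le C(y\,d(Y))^{1/2}m(z,y)$, so $d(Y)\ge cy$. Since $Y$ precedes $t$ by at least $y^2$, a
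Harnack chain of bounded length joins $Y$ to $(x',\psi(z)+y,t)$. This proves the lower bound.
\end{proof}

\begin{definition}
We denote by $\cG=\cG(L,\Lambda)$ the set of functions $v\in C(\R^{n+1})$ such that, for some
$\Lip$ function $\psi$ with constant $L$ and $\psi(0)=0$, the function $v$ vanishes outside
$\Omega$, is caloric in $\Omega$, and satisfies $\Lambda^{-1}d\le v\le\Lambda d$ there. We write
$\Omega_v$ for $\Omega$ when needed.
\end{definition}

\begin{lemma}\label{lem:mono}
If $v\in\cG$, then $|\nabla v|+d|D^2v|\le C(n,L,\Lambda)$ and $\partial_nv\ge\Lambda^{-1}$ in
$\Omega$.
\end{lemma}

\begin{proof}
The first bound is an interior estimate. For $s>0$, let
$f=(v+s/\Lambda-v(\cdot+se_n))_+$ in $\Omega$ and $f=0$ elsewhere. Then $f$ is continuous,
bounded and subcaloric in $\R^{n+1}$. Hence $f(x,t)$ is at most the Gaussian average of
$f(\cdot,t-T)$. For $T$ large, $f(\cdot,t-T)$ vanishes on a ball of radius $\sqrt T$ within
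distance $C\sqrt T$ of $x$. It follows that $\sup f\le(1-c)\sup f$, so $f=0$.
\end{proof}

The class $\cG$ is invariant under the rescalings $r^{-1}v(x_0+rx,t_0+r^2t)$ with
$(x_0,t_0)\in\Gamma$, and it is compact. Here and below, convergence of solutions means locally
uniform convergence of the functions and of their graphs $\psi$. It implies smooth
convergence inside the limit domain.

\begin{lemma}\label{lem:comp}
Let $u_k$ be as in Lemma \ref{lem:growth}, with the same $L$ and $M$, in boxes $C_{R_k}$ with
$R_k\to\infty$. Assume that $m_k(z,r)\to1$ for all $z$ and $r$. Then a subsequence converges to
some $v\in\cG$. If the $u_k$ are viscosity solutions and $h_k\to1$ locally uniformly, then $v$
is a viscosity solution with $h\equiv1$.
\end{lemma}

\begin{proof}
On compact sets, \eqref{eq:growth} and \eqref{eq:adm} give $u_k(z;y)\le Cy^{1/2}$. With interior
estimates this yields compactness, and \eqref{eq:growth} passes to the limit.

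Suppose that $\varphi$ violates (V1) for $v$, say at the origin. For $\delta$ small and $K$
large, $\tilde\varphi=(1-\delta)\varphi+K\varphi^2-|x|^2+t$ is strictly subcaloric and satisfies
$|\nabla\tilde\varphi|>1+\delta$ in a small closed backward cylinder. There,
$\tilde\varphi<v$ on $\{\tilde\varphi\ge0\}\setminus\{0\}$. Slide $\tilde\varphi$ in the direction
of $\nabla\varphi(0)$. For $k$ large, some small translate touches $u_k$ from below at a point
of its own nonnegativity set, away from the parabolic boundary. This point is not in
$\Omega_k$, so it is on $\Gamma_k$, which contradicts (V1) for $u_k$. For (V2), note that
$\partial_n\varphi(0)\ge\Lambda^{-1}$, and argue in the same way on $\overline\Omega_k$ with
$(1+\delta)\varphi-K\varphi^2+|x|^2-t$.
\end{proof}

\section{Blow-up limits are viscosity solutions}\label{sec:blow}

Given a solution $u$ and $z_0=(x_0',t_0)$, we set
\[
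u_{z_0,r}(x,t)=\frac{u(x_0'+rx',\psi(z_0)+rx_n,t_0+r^2t)}{r\,m(z_0,r)} .
\]
This is a solution with datum $h(x_0'+rx',t_0+r^2t)/m(z_0,r)$. Surface measure is only lower
semicontinuous, so we cannot pass to the limit in \eqref{eq:weak} directly.

\subsection{A substitute for stationarity}

Let $q=|\nabla u|^2$, and define in $\Omega$
\[
E=2u|D^2u|^2+4uu_t^2,\qquad F=u\nabla q-(q-1)\nabla u+4uu_t\nabla u,\qquad g=(3q+1)u.
\]
We extend these functions by zero. Since $\Delta q=q_t+2|D^2u|^2$, we have
\[
\Div(u\nabla q-q\nabla u)=2u|D^2u|^2+uq_t-qu_t,\qquad
\Div(uu_t\nabla u)=qu_t+\tfrac12uq_t+uu_t^2,
\]
and therefore
\begin{equation}\label{eq:div}
\Div F-g_t=E\qquad\text{in }\Omega.
\end{equation}
We write $\cD[u](\eta)=\int(g\eta_t-F\cdot\nabla\eta)\,dx\,dt$.

\begin{proposition}\label{prop:id}
Let $u$ be a weak solution in $C_1$ with $h$ $M$-admissible in $Q_1$, and let
$O=\{z\in Q_{1/2},\ |d|<r_0\}$. Then $E,F,g\in L^1_\loc(O)$, and for all $\eta\in C_c^\infty(O)$
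\begin{equation}\label{eq:id}
\cD[u](\eta)=\int E\eta\,dx\,dt+\int_\Gamma h(1-h^2)\eta\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1.}
Let $N(z)=\sup_{y<r_0}\big(m(z,y)+m(z,y)^{-1}\big)$. By Jensen's inequality, $N$ is bounded by the
maximal function of $(h+h^{-1})\chi_{Q_1}$, so $N\in L^{10}(Q_{1/2})$. Lemma \ref{lem:growth}
gives
\begin{equation}\label{eq:Fbound}
|F(z;y)|+y^{-1}|g(z;y)|\le C\big(1+m(z,y)\big)^3\le CN(z)^3.
\end{equation}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on
$[2,\infty)$. Testing \eqref{eq:div} with $\eta\zeta(u/\eps)$, we find
\begin{equation}\label{eq:ideps}
\int(g\eta_t-F\cdot\nabla\eta)\zeta(u/\eps)=\int E\eta\,\zeta(u/\eps)+\int I_\eps(z)\,dz,
\end{equation}
where
\[
I_\eps(z)=\frac1\eps\int_0^{r_0}\big[(F\cdot\nabla u-gu_t)\,\eta\,\zeta'(u/\eps)\big](z;y)\,dy .
\]
The integrand is at most $CN^4$ in absolute value, and it vanishes unless
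$\eps/(CN)\le y\le CN\eps$. Thus $|I_\eps|\le CN^5\in L^1$. Taking $\eta\ge0$ and letting
$\eps\to0$, we obtain $E\in L^1_\loc(O)$.

\step{Step 2.}
We claim that $u_{z,r}\to(\nu(z)\cdot x)_+$ as $r\to0$, for a.e.\ $z\in Q_{1/2}$. The functions
$A_j(z)=\int_0^{1/j}E(z;y)\,dy$, with $j$ large, are locally integrable and decrease to zero
a.e. Let $z$ be a point where $A_j(z)\to0$ and which is a Lebesgue point, with respect to the
cubes $Q_r$, of $h$, $\log h$, $\nabla'\psi$ and all the $A_j$. Then $m(z,r)\to h(z)$, and for
all $R$ and $j$
\[
\limsup_{r\to0}\int_{C_R}E[u_{z,r}]
=\limsup_{r\to0}\frac{1}{m(z,r)^3r^{n+1}}\int_{C_{Rr}(z)}E\le C_R\,\frac{A_j(z)}{h(z)^3}.
\]
So every limit $v$ given by Lemma \ref{lem:comp} satisfies $D^2v=0$ and $v_t=0$ in $\Omega_v$.
The rescalings of $\nabla'\psi$ converge in $L^1_\loc$ to the constant $\nabla'\psi(z)$. Hence
$v=a(\nu(z)\cdot x)_+$ for some $a>0$, and the surface measures converge. The rescaled data
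tend to $1$ in $L^1_\loc$, so \eqref{eq:weak} passes to the limit and gives $a=1$.

\step{Step 3.}
At such a point $z$, as $y\to0$,
\[
u(z;y)/y\to h\nu_n,\qquad\nabla u(z;y)\to h\nu,\qquad yD^2u(z;y)\to0 .
\]
Consequently $(F\cdot\nabla u-gu_t)(z;y)\to h^2(1-h^2)$. Substituting $y=\eps s$, we get
\[
I_\eps(z)\to h^2(1-h^2)\,\eta\int_0^\infty\zeta'(h\nu_ns)\,ds=\frac{h(1-h^2)\,\eta}{\nu_n}.
\]
Dominated convergence in \eqref{eq:ideps} proves \eqref{eq:id}.
\end{proof}

\subsection{Passing to the limit}

For $v\in\cG$ consider the following two properties, required for all
$0\le\eta\in C_c^\infty(\R^{n+1})$ and all unit vectors $e\in\R^n$:
\begin{align}
\int v(\Delta\eta+\eta_t)&\ge-\int_{\Omega_v}\partial_e\eta,\label{eq:R1}\\
\cD[v](\eta)&\ge0.\label{eq:R2}
\end{align}
Both are invariant under rescaling. Both are preserved by limits in $\cG$, since $F$ and $g$
are locally uniformly bounded and converge a.e. Suppose that $v=a(e\cdot x+b)_+$ for $t<0$,
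with $a>0$. For $\eta$ supported in $\{t<0\}$, the left-hand sides of \eqref{eq:R1} and
\eqref{eq:R2} equal $a\int_\Gamma\eta\,d\sigma$ and $a(1-a^2)\int_\Gamma\eta\,d\sigma$. So in this
case
\begin{equation}\label{eq:planes}
\eqref{eq:R1}\implies a\ge1,\qquad\qquad\eqref{eq:R2}\implies a\le1.
\end{equation}

\begin{lemma}\label{lem:relax}
Let $v\in\cG$. If \eqref{eq:R2} holds, then $|\nabla v|\le1$. If \eqref{eq:R1} holds and
$|\nabla v|\le1$, then $v$ is a viscosity solution with $h\equiv1$.
\end{lemma}

\begin{proof}
By the rescaling at a point $X\in\Omega$ we mean the rescaling with $r=d(X)$, centered at the
point of $\Gamma$ below $X$. It sends $X$ to $(e_n,0)$.

Let $a=\sup_\Omega|\nabla v|$, and rescale at points where the supremum is approached. We
obtain a limit $w\in\cG$ with $|\nabla w|\le a$ and $\nabla w(e_n,0)=ae$, $|e|=1$. By the strong
maximum principle, $\partial_ew=a$ in $\Omega_w\cap\{t<0\}$. There $\nabla w=ae$ and $w_t=0$. So
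$w=a(e\cdot x+b)_+$ for $t<0$, and \eqref{eq:planes} proves the first assertion.

The bound $|\nabla v|\le1$ implies (V1). Let $\varphi$ be as in (V2), let $p=\nabla\varphi(X_0)$,
and let $w$ be a blow-up limit of $v$ at $X_0$. Then $0<w\le p\cdot x$ in
$\Omega_w\cap\{t\le0\}$. Put
\[
e=\frac p{|p|},\qquad a=\sup_{\Omega_w\cap\{t\le0\}}\frac{w}{e\cdot x}\in(0,|p|].
\]
Let $w_k$ be the rescalings of $w$ at points where this supremum is approached. For suitable
$b_k\in\R$ we have $w_k\le a(e\cdot x+b_k)$ in $\Omega_{w_k}\cap\{t\le0\}$, and the ratio of the
two sides at $(e_n,0)$ tends to $1$. Since $\Lambda^{-1}\le w_k(e_n,0)\le\Lambda$, the $b_k$ are
bounded. By the strong maximum principle, a limit of the $w_k$ equals $a(e\cdot x+b)_+$ for
$t<0$. Then \eqref{eq:planes} gives $|p|\ge a\ge1$.
\end{proof}

\begin{proposition}\label{prop:blow}
Let $u$ be a weak solution in $U$ with $\log h\in\mathrm{VMO}_\loc(U')$, or a viscosity
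solution in $U$. Let $z_k$ stay in a compact subset of $U'$, and let $r_k\to0$. Then a
subsequence of $u_k=u_{z_k,r_k}$ converges to a viscosity solution $v\in\cG$ with $h\equiv1$.
For weak solutions we also have, for all $\eta\in C_c^\infty(\R^{n+1})$,
\begin{equation}\label{eq:limits}
\int\eta\,d\sigma_k\to\int v(\Delta\eta+\eta_t),\qquad\int E[u_k]\eta\to\cD[v](\eta).
\end{equation}
\end{proposition}

\begin{proof}
For viscosity solutions this is Lemma \ref{lem:comp}. For weak solutions, $\log h_k$ has mean
zero on $Q_1$, and its BMO norm on each $Q_R$ tends to zero. Hence $m_k(z,r)\to1$ and, by the
John--Nirenberg inequality, $h_k^{\pm1}\to1$ in $L^{10}_\loc$. Lemma \ref{lem:comp} gives a
limit $v\in\cG$, and \eqref{eq:weak} gives the first limit in \eqref{eq:limits}. For
$\eta\ge0$ we have
\[
-\int_{\Omega_k}\partial_e\eta=\int\eta\,e\cdot\nu_k\,d\sigma_k\le\int\eta\,d\sigma_k,
\]
so $v$ satisfies \eqref{eq:R1}.

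By the first inequality in \eqref{eq:Fbound} and the maximal theorem, $F[u_k]$ and $g[u_k]$ are
bounded in $L^{10/3}_\loc$. They converge a.e., and hence in $L^1_\loc$. The boundary term in
\eqref{eq:id} tends to zero. This proves the second limit in \eqref{eq:limits}, and with it
\eqref{eq:R2}. We conclude by Lemma \ref{lem:relax}.
\end{proof}

\section{Classification of global solutions}\label{sec:global}

By Lemma \ref{lem:mono} there is $\Lambda_1=\Lambda_1(n,L,\Lambda)$ such that every $v\in\cG$
satisfies $\Lambda_1^{-1}\le\partial_nv\le|\nabla v|\le\Lambda_1$ in $\Omega$. For $\tau\in\R^n$
we define, in $\Omega$,
\begin{equation}\label{eq:Ptau}
P_\tau=\tau\cdot\nabla v-\frac{1+|\nabla v|^2}{2},\qquad\text{so that}\qquad
(\partial_t-\Delta)P_\tau=|D^2v|^2 .
\end{equation}
Since $\nabla v$ is not known to be continuous up to $\Gamma$, we express lower bounds on
$P_\tau$ through the values of $v$ at two points.

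\begin{lemma}\label{lem:two}
Let $v\in\cG$, $(\xi,t)\in\overline\Omega$, $x\in\R^n$, $\eps>0$ and $c_0\in\R$. Assume that
$P_\tau(\cdot,t)\ge c_0$ at the points of $\{v(\cdot,t)>0\}$ in a neighborhood of the segment
$[\xi,x]$. Then
\[
v(x,t)-v(\xi,t)+\frac{|x-\xi-\eps\tau|^2-\eps^2}{2\eps}\ge\eps c_0 .
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $(\xi,t)\in\Omega$. Let $w=x-\xi-\eps\tau$,
$J=(|w|^2-\eps^2)/(2\eps)$ and $f(s)=v(\xi+s(x-\xi),t)$. The function $f$ is Lipschitz, and
where $f>0$ we have
\[
f'+J=\eps P_\tau+\frac{|w+\eps\nabla v|^2}{2\eps}\ge\eps c_0 .
\]
If $J\ge\eps c_0$, then $f'+J\ge\eps c_0$ also holds a.e.\ on $\{f=0\}$, where $f'=0$. If
$J<\eps c_0$, then $f$ increases as long as it is positive, so it never vanishes. In both
cases we integrate over $[0,1]$.
\end{proof}

\begin{proposition}\label{prop:harnack}
There is $\rho=\rho(n,L,\Lambda)>0$, and for each $c_0>0$ there is
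$\kappa=\kappa(n,L,\Lambda,c_0)>0$, with the following property. Let $v\in\cG$ be a viscosity
solution with $h\equiv1$, and let $\tau\in\R^n$. If
\[
P_\tau\ge0\ \text{ in }\Omega\qquad\text{and}\qquad P_\tau\ge c_0\ \text{ in }C_2\cap\{v\ge\rho/2\},
\]
then $P_\tau\ge\kappa\,\partial_nv$ in $\Omega\cap C_{1/2}$.
\end{proposition}

\begin{proof}
Fix a smooth function $\theta$ with $|\theta|\le1$, $\theta=1$ in $C_{1/2}$ and $\theta=-1$
outside $C_{3/4}$. Let $\gamma(r)=r+r^2$, and let $S=S(n,L,\Lambda)$ be an upper bound for
$\gamma(v)$ in $C_2$. Choose $A$, $\rho$ and $\kappa\le1$, in this order, so that
\begin{gather}
A>\|\nabla\theta\|_\infty,\qquad
4A\Lambda_1^{-2}>\Lambda_1\|\Delta\theta-\theta_t\|_\infty+\|\nabla\theta\|_\infty^2,\label{eq:A}\\
2A\gamma(2\rho)<\Lambda_1^{-1},\qquad\kappa(\Lambda_1+2AS)<\min\{c_0,1\}.\label{eq:rk}
\end{gather}
Let $K$ be large, depending on $|\tau|$ and $\Lambda_1$, and let $\eps>0$ be small, depending on
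all of the above. Put $a=\eps\kappa A$ and $f_\pm(r)=r\pm a\gamma(r)$. For $\lambda\in[0,2]$ define
\begin{gather*}
\Phi_\lambda(x,t,\xi,s)=f_-(v(x,t))-f_+(v(\xi,s))+\frac{|w|^2-\eps^2}{2\eps},\\
w=x-\xi-\eps\tau-\eps\kappa\big(\lambda-\theta(\xi,s)\big)e_n,
\end{gather*}
on the compact set
$\Sigma=\{(\xi,s)\in\overline{\Omega\cap C_1},\ |x-\xi|\le K\eps,\ |t|\le1\}$. Let
$\Sigma_0=\Sigma\cap\{t=s\}$. We shall prove that $\Phi_0\ge0$ on $\Sigma_0$.

\step{Step 1.}
We show that $\Phi_\lambda>0$ at three kinds of points of $\Sigma_0$. If $|x-\xi|=K\eps$, then
\[
\Phi_\lambda\ge\eps\Big(-\Lambda_1K-1+\tfrac12(K-|\tau|-3)^2-\tfrac12\Big)>0 .
\]
For the other two we apply Lemma \ref{lem:two} with the vector
$\tau'=\tau+\kappa(\lambda-\theta(\xi,t))e_n$, for which
$P_{\tau'}=P_\tau+\kappa(\lambda-\theta(\xi,t))\partial_nv$. If $v(\xi,t)\ge\rho$, then a
neighborhood of the segment lies in $C_2\cap\{v\ge\rho/2\}$, and by \eqref{eq:rk}
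\[
\Phi_\lambda\ge\eps(c_0-\kappa\Lambda_1-2\kappa AS)>0 .
\]
If $v(\xi,t)\le\rho$ and $\lambda-\theta(\xi,t)\ge1$, then $v(x,t)\le2\rho$, and by \eqref{eq:rk}
\[
\Phi_\lambda\ge\eps\kappa\big(\Lambda_1^{-1}-2A\gamma(2\rho)\big)>0 .
\]

\step{Step 2.}
By Step 1, $\Phi_2>0$ on $\Sigma_0$. Suppose that $\min_{\Sigma_0}\Phi_0<0$. Then
$\min_{\Sigma_0}\Phi_\lambda=0$ for some $\lambda\in(0,2)$. By Step 1, every zero of $\Phi_\lambda$
in $\Sigma_0$ satisfies $|x-\xi|<K\eps$ and $(\xi,t)\in C_{3/4}$.

Let $(x,t,\xi,s)$ be a minimum point of $\Phi_\lambda+k(t-s)^2$ on $\Sigma$. The minimum is
nonpositive. As $k\to\infty$ with $\eps$ fixed, these points therefore accumulate only at zeros
of $\Phi_\lambda$ in $\Sigma_0$. So at these points
\begin{equation}\label{eq:small}
-o(1)\le\Phi_\lambda\le0,
\end{equation}
and for $k$ large the only constraint which can be active is $(\xi,s)\in\overline\Omega$. We now
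exclude all possible positions of the two points.

\step{Case 1: $v(x,t)=0$.}
By \eqref{eq:small}, $|w|\ge(1-o(1))\eps$. Keep $(\xi,s)$ fixed. Minimality gives
$(1-a)v\ge f_-(v)\ge\varphi$ near $(x,t)$, where $\varphi$ is smooth and satisfies $\varphi=0$ and
$\nabla\varphi=-w/\eps$ at $(x,t)$. Since $w\ne0$, the point $(x,t)$ lies on $\Gamma$. Then (V1)
yields $|w|\le(1-a)\eps$, which is false for $k$ large.

\step{Case 2: $(\xi,s)\in\Gamma$.}
Since $f_-(v)\ge0$ in $C_2$, \eqref{eq:small} gives $|w|\le\eps$. Keep $(x,t)$ fixed. Minimality
gives $(1+a)v\le f_+(v)\le\varphi$ in $\overline\Omega$ near $(\xi,s)$, where $\varphi$ is smooth and
satisfies $\varphi=0$ and $\nabla\varphi=-w/\eps+\kappa w_n\nabla\theta$ at $(\xi,s)$. Then (V2)
yields $1+\eps\kappa A\le1+\eps\kappa\|\nabla\theta\|_\infty$, contrary to \eqref{eq:A}.

\step{Case 3: both points lie in $\Omega$.}
Differentiating in $x$ gives $w=-\eps f_-'(v)\nabla v(x,t)$, so $|w|\le\Lambda_1\eps$. Now
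translate $(x,t)$ and $(\xi,s)$ by the same vector of $\R^{n+1}$. This leaves $t-s$ unchanged,
and it changes $w$ only through $\theta$. Apply $\Delta-\partial_t$ in the translation variable.
Since $(\Delta-\partial_t)f_\pm(v)=\pm2a|\nabla v|^2$, we find at the minimum
\begin{align*}
0&\le-2a\big(|\nabla v(x,t)|^2+|\nabla v(\xi,s)|^2\big)
+\kappa w_n(\Delta\theta-\theta_t)+\eps\kappa^2|\nabla\theta|^2\\
&\le\eps\kappa\big(-4A\Lambda_1^{-2}+\Lambda_1\|\Delta\theta-\theta_t\|_\infty
+\|\nabla\theta\|_\infty^2\big),
\end{align*}
again contrary to \eqref{eq:A}.

\step{Step 3.}
We have shown that $\Phi_0\ge0$ on $\Sigma_0$ for all small $\eps$. Given
$(\xi,t)\in\Omega\cap C_{1/2}$, take $x=\xi+\eps(\tau-\kappa e_n-\nabla v(\xi,t))$, so that
$w=-\eps\nabla v(\xi,t)$. Dividing by $\eps$ and letting $\eps\to0$, we obtain
$P_\tau-\kappa\partial_nv-2\kappa A\gamma(v)\ge0$ at $(\xi,t)$.
\end{proof}

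\begin{proposition}\label{prop:liouville}
If $v\in\cG$ is a viscosity solution with $h\equiv1$, then $v=(\nu\cdot x)_+$ for some unit
vector $\nu$.
\end{proposition}

\begin{proof}
Fix $R_k\to\infty$ such that $v_k=R_k^{-1}v(R_kx,R_k^2t)$ converges to a viscosity solution
$v_\infty\in\cG$. Consider the closed set
\[
\mathcal T=\{\tau\in\R^n:P_\tau[v]\ge0\text{ in }\Omega\}.
\]
It does not contain $0$, and its interior contains all large multiples of $e_n$. Let
$\tau\in\partial\mathcal T$. Since $\nabla v$ is bounded, $\inf_\Omega P_\tau[v]=0$.

Suppose that $P_\tau[v_\infty]>0$ everywhere in $\Omega_{v_\infty}$. Then there is $c_0>0$ such
that $P_\tau[v_k]\ge c_0$ in $C_2\cap\{v_k\ge\rho/2\}$ for all large $k$. Proposition
\ref{prop:harnack} gives $P_\tau[v]\ge\kappa/\Lambda_1$ in $\Omega\cap C_{R_k/2}$ for all large
$k$, a contradiction.

So the nonnegative function $P_\tau[v_\infty]$ vanishes somewhere in $\Omega_{v_\infty}$. By
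\eqref{eq:Ptau} and the strong maximum principle, $P_\tau[v_\infty]$ and $D^2v_\infty$ vanish at
all earlier times. Thus $v_\infty=(\nu\cdot x+b)_+$ for all sufficiently negative $t$, and
$|\nu|=1$ by (V1) and (V2). The vector $\nu$ is determined by $v_\infty$, so it does not depend
on $\tau$. The equation $P_\tau[v_\infty]=0$ reads $\tau\cdot\nu=1$.

We have proved that $\partial\mathcal T$ lies in the hyperplane $\{\tau\cdot\nu=1\}$. A closed set
with nonempty interior and with this property contains one of the two closed half-spaces. In
particular $\nu\in\mathcal T$. Since $P_\nu=-\frac12|\nabla v-\nu|^2$, we conclude that
$\nabla v=\nu$, and hence $v_t=0$, in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We may assume that $\psi(0)=0$. In case (b) we have $u\le d$ in $\Omega$, and testing
\eqref{eq:weak} with cutoff functions gives $h\le C$. So in all three cases Lemma
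\ref{lem:growth} applies at every scale, and $u\in\cG$. In cases (a) and (b), \eqref{eq:R1}
follows from $h\ge1$. In case (a), \eqref{eq:R2} follows from \eqref{eq:id}. Lemma
\ref{lem:relax} thus reduces (a) and (b) to (c), which is Proposition \ref{prop:liouville}.
\end{proof}

\begin{corollary}\label{cor:flat}
Let $u$ be as in Proposition \ref{prop:blow}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every limit $v$ in that proposition is $(\nu\cdot x)_+$, with $|\nu|=1$ and
$\nu_n\ge(1+L^2)^{-1/2}$.
\item For $z$ in a compact subset of $U'$ and $y$ small, $\partial_nu(z;y)\ge m(z,y)/(2L)$.
\item If $u$ is a weak solution and $h$ is continuous and positive, then $u$ is a viscosity
solution.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Proposition \ref{prop:liouville}. Part (ii) follows from (i) by
contradiction, since $\partial_nu_{z,y}(e_n,0)=\partial_nu(z;y)/m(z,y)$. For (iii), blow up at the
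contact point, and let $p=\nabla\varphi(X_0)$. In (V1) we obtain $p\cdot x\le h(X_0)(\nu\cdot x)_+$
for all $x$, so $|p|\le h(X_0)$. In (V2) we obtain $p\cdot\nu\ge h(X_0)$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

\subsection{Regularity in time}

We begin by showing that, for weak solutions, the $\Lip$ condition follows from the equation.

\begin{lemma}\label{lem:time}
Let $\psi$ be continuous, with $|\nabla'\psi|\le L$. If $u$ is a weak solution in $U$ and $\log h$
is locally bounded, then $\psi$ is locally $\Lip$ in $U'$.
\end{lemma}

\begin{proof}
Fix a point of $\Gamma\cap U$ and a space-time box around it, compactly contained in $U$, such
that $\Gamma$ stays away from the two faces orthogonal to $e_n$. All points of $\Gamma$ considered
below are close to the fixed one, and all radii are small. Constants may depend on $u$ and on
the box.

\step{Step 1: $u$ is locally $\Lip$.}
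The measure $\mu=h\sigma$ gives mass at most $Cr^{n+1}$ to any parabolic cylinder of radius $r$.
Up to a caloric function, $-u$ is the heat potential of the restriction of $\mu$ to the box. Let
$(x_0,t_0)\in\Gamma$ and $Z=B_r(x_0)\times(t_0-r^2,t_0+r^2)$. The part of $\mu$ within distance
$4r$ of $(x_0,t_0)$ has potential at most $Cr$. The potential $V$ of the rest satisfies
$|D^2V|+|V_t|\le C/r$ in $Z$. So $|u-\ell|\le Cr$ in $Z$, for some affine function $\ell(x)$. As
$u\ge0$ and $u(x_0,t_0)=0$, this forces $|\ell|\le Cr$ in $Z$. Thus $u$ is bounded by a multiple of
the parabolic distance to $\Gamma$, and interior estimates finish this step.

\step{Step 2: there is $K\ge1$ such that}
\begin{equation}\label{eq:advance}
\psi(x',t+s)\ge\psi(x',t)-K\sqrt s\qquad\text{for small }s>0 .
\end{equation}
Translate so that $(x',t)=0$ and $\psi(0)=0$. For $a\ge0$ let
\[
A(a)=\{t\in[0,s]:\psi(0,t)<-a\},\qquad\delta=|A(a)|.
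\]
At times in $[0,s]\setminus A(a)$, which include $t=0$, the function $u$ vanishes on the cone
$\{x_n\le-a-L|x'|\}$. Every $t\in[0,s]$ is preceded by such a time $t'$ with $t-t'\le\delta$. If
$x_n=-a-y$ and $|x'|\le y/(2L)$, then the ball $B=B_{y/(4L)}(x)$ lies in the cone. Either
$u(x,t)=0$, or $y$ is small and Step 1 gives $u\le C\sqrt\delta$ in $B\times[t',t]$. In the
latter case we compare the subcaloric function $u$ with a multiple of
$|\tilde x-x|^2+2n(\tilde t-t')$. We obtain
\[
u(x,t)\le C\sqrt\delta\,\min\{1,\delta/y^2\}.
\]
For $b>0$, let $D=\{|x'|\le b/(2L),\ x_n\le-a-b\}$. It follows that
$\int_Du(x,t)\,dx\le Cb^{n-1}\delta$, and this integral is zero if $t\notin A(a)$.

Take $\eta(x)\ge0$ supported in $D$, with $|\Delta\eta|\le Cb^{-2}$ and $\eta=1$ on
$\{|x'|\le b/(4L),\ x_n\le-a-3b/2\}$. Since $u$ vanishes near the lower face of the box, we may
test the equation with $\eta$ and integrate over $[0,s]$. This gives
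\[
c\,b^{n-1}|A(a+2b)|\le\int_{\{0<t<s\}}\eta\,d\mu\le\int_0^s\!\!\int u\Delta\eta\le Cb^{n-3}|A(a)|^2 .
\]
Let $b_j=2^{-j-2}K\sqrt s$, $a_0=0$ and $a_{j+1}=a_j+2b_j$. If $K$ is large, induction gives
$|A(a_j)|\le4^{-j}s$. So the relatively open set $A(K\sqrt s)$ has measure zero, and is empty.
This proves \eqref{eq:advance}.

\step{Step 3: $u(z;y)\ge cy$.}
Translate so that $z=0$ and $\psi(0)=0$. By \eqref{eq:advance}, near the origin $\Omega$ contains
\[
\mathcal K=\{x_n>L|x'|+K|t|^{1/2},\ t\le0\}.
\]
Let $f(r)=u(2Kre_n,-r^2)$ and $\vartheta\le1/4$. Suppose first that $\psi(0,t)\le-r$ for all
$t\in[-r^2,-4\vartheta^2r^2]$. At those times $\Omega$ contains $\{x_n>L|x'|-r\}$. Harnack's
inequality in this set and in $\mathcal K$ gives $f(\vartheta r)\ge cf(2\vartheta r)\ge c_1f(r)$,
with $c_1$ independent of $\vartheta$. We fix $\vartheta\le c_1$.

In the opposite case, \eqref{eq:advance} gives $|\psi(0,t)|\le(K+1)r$ for all
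$t\in[-4\vartheta^2r^2,0]$. Testing \eqref{eq:weak} with a cutoff function, we find a point
$Y\in B_{Cr}\times(-4\vartheta^2r^2,-2\vartheta^2r^2)$ with $u(Y)\ge cr$. By Step 1, $\Omega$ contains
a cylinder of radius $cr$ around $Y$, and hence all its upward translates. We follow a Harnack
chain through these translates and then through $\mathcal K$, and obtain
$f(\vartheta r)\ge c_2\vartheta r$.

In both cases $f(\vartheta r)/(\vartheta r)\ge\min\{f(r)/r,c_2\}$. We iterate from a fixed small
radius, at which $f$ is bounded below uniformly in $z$ by compactness. One more application of
Harnack's inequality in $\mathcal K$ gives $u(ye_n,0)\ge cy$ for all small $y$.

Finally, if $\psi(x',t_2)=\psi(x',t_1)+y$ with $y>0$, then Steps 3 and 1 give
\[
cy\le u(x',\psi(x',t_2),t_1)-u(x',\psi(x',t_2),t_2)\le C|t_1-t_2|^{1/2}.\qedhere
\]
\end{proof}

\subsection{Improvement of flatness}

Let $u$ be a viscosity solution with $\Lip$ free boundary. By Corollary \ref{cor:flat}(ii), near a
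given point of $\Gamma$ we can define $\Psi(x',y,t)$ for $y\ge0$ by
\[
u(x',\Psi(x',y,t),t)=y,\qquad\Psi(x',0,t)=\psi(x',t).
\]
We write $Q_r^+(z)=\{(x',t)\in Q_r(z),\ 0\le y<r\}$, and $\nabla$ now acts on $(x',y)$. By Lemma
\ref{lem:growth}, there is $\Lambda$ such that
\begin{equation}\label{eq:struct}
\Lambda^{-1}\le h\le\Lambda,\qquad\Psi_y\ge\Lambda^{-1},\qquad
y^{j-1}|D^j\Psi|\le\Lambda\quad(1\le j\le3).
\end{equation}
These bounds are invariant under the rescaling $r^{-1}\Psi(rx',ry,r^2t)$. Problem \eqref{eq:P}
becomes
\begin{equation}\label{eq:hod}
\Psi_t=a(\nabla\Psi):D^2\Psi\ \text{ for }y>0,\qquad
h\Psi_y=\sqrt{1+|\nabla'\Psi|^2}\ \text{ for }y=0,
\end{equation}
where $a(p)\xi\cdot\xi=|\xi'-p'\xi_n/p_n|^2+\xi_n^2/p_n^2$.

The boundary condition holds in the following sense. If a smooth function $\chi$ touches $\Psi$
from below at a point of $\{y=0\}$, then $h\chi_y\le\sqrt{1+|\nabla'\chi|^2}$ there. If it touches
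from above, the reverse inequality holds. Indeed, when $\chi_y>0$ we invert $\chi$ in $y$ and apply
(V2) or (V1), respectively. The case $\chi_y\le0$ is trivial in the first situation and
impossible in the second.

We call an affine function $\ell=b+p\cdot(x',y)$ \emph{compatible} at $z$ if
$h(z)p_n=\sqrt{1+|p'|^2}$.

\begin{lemma}\label{lem:iof}
Given $\Lambda$ and $\alpha\in(0,1)$, there are $\vartheta,\delta\in(0,1)$ such that the following
holds. Let $\Psi$ satisfy \eqref{eq:struct} and \eqref{eq:hod} in $Q_1^+$, let $\ell$ be compatible
at $0$, and let $0<\eps\le\delta$. If
\[
|\Psi-\ell|\le\eps\ \text{ in }Q_1^+,\qquad|h-h(0)|\le\delta\eps\ \text{ in }Q_1,
\]
then $|\Psi-\tilde\ell|\le\vartheta^{1+\alpha}\eps$ in $Q_\vartheta^+$, for some $\tilde\ell$
compatible at $0$.
\end{lemma}

\begin{proof}
The number $\vartheta$ is fixed in Step 2. Suppose that the statement fails along a sequence
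$\delta_k\to0$, and let $w_k=(\Psi_k-\ell_k)/\eps_k$. By \eqref{eq:struct} and interpolation,
$\nabla\Psi_k-\nabla\ell_k\to0$ locally uniformly in $\{y>0\}$. So we may assume that
$\nabla\ell_k\to p$, with $p_n\ge\Lambda^{-1}$ and $|p|\le\Lambda$, and that $h_k(0)\to h_0$.

\step{Step 1: compactness.}
The $w_k$ solve uniformly parabolic linear equations in $\{y>0\}$. A function $\chi$ which touches
$w_k$ or $-w_k$ from below on $\{y=0\}$ satisfies
\begin{equation}\label{eq:obl}
\chi_y\le\Lambda|\nabla'\chi|+e,\qquad\text{with }e=C\delta_k .
\end{equation}
Let $w$ be any function with these properties in $Q_1^+$, for some $e\ge0$, and with $0\le w\le1$.
Replacing $w$ by $1-w$, we may assume that $w(0,\frac12,-\frac78)\ge\frac12$. Take a smooth
$\theta(z)$ with $|\theta|\le1$, $\theta=1$ in $Q_{1/2}$ and $\theta=-1$ outside $Q_{3/4}$. Choose
$A>\Lambda\|\nabla'\theta\|_\infty+1$ so large that $\theta+A(y+y^2)$ is a strict subsolution, and
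then $\rho\le\frac12$ with $A(\rho+\rho^2)\le1$. By the Krylov--Safonov Harnack inequality,
$w\ge2\kappa$ on $\overline Q_{3/4}\times\{y=\rho\}$, for some $\kappa(n,\Lambda)>0$.

If $e\le\kappa$, then $w-\kappa(\theta+A(y+y^2))$ has no negative minimum on
$\overline Q_{3/4}\times\{0\le y\le\rho\}$. Indeed, it is nonnegative where $y=\rho$ or
$z\in\partial Q_{3/4}$, and the equation and \eqref{eq:obl} exclude the remaining points. So
$w\ge\kappa$ in $Q_\rho^+$. After rescaling, this says that
\[
\osc_{Q^+_{\rho r}(z)}w_k\le(1-\kappa)\max\Big\{\osc_{Q_r^+(z)}w_k,\ C\delta_kr\Big\}
\qquad\text{whenever }Q_r(z)\subset Q_1 .
\]
Together with the interior H\"older estimate, this makes the $w_k$ uniformly H\"older continuous in
$Q^+_{1/2}$. Let $w$ be a limit.

\step{Step 2: the limit problem.}
In the viscosity sense, $w$ solves
\begin{equation}\label{eq:lin}
\mathcal Lw:=w_t-a(p):D^2w=0\ \text{ for }y>0,\qquad
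\mathcal Bw:=h_0w_y-\frac{p'\cdot\nabla'w}{\sqrt{1+|p'|^2}}=0\ \text{ for }y=0 .
\end{equation}
To check the boundary condition, let $\chi$ touch $w$ strictly from below on $\{y=0\}$. For $s>0$
and $K$ large, $\chi-sy+Ky^2$ still does so, and it is a strict subsolution of all the equations
near the contact point. Up to additive constants, it therefore touches $w_k$ at nearby points of
$\{y=0\}$. We expand the boundary condition in \eqref{eq:hod} to first order in $\eps_k$, and let
$k\to\infty$ and $s\to0$. This gives $\mathcal B\chi\le0$. The other inequality is symmetric.

Since $h_0p_n=\sqrt{1+|p'|^2}$, $\mathcal Bw$ is a positive multiple of the conormal derivative
$a(p)\nabla w\cdot e_n$. So in the variables $(x',p\cdot(x',y))$, \eqref{eq:lin} is the Neumann
problem for the heat equation in a half-space. In a cylinder centered on the hyperplane, let $H$ be
the caloric function whose boundary values are the even reflection of $w$. Comparing $w$ with
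$H\pm sy$ and letting $s\to0$ shows that $w=H$. Hence $w$ is smooth up to $\{y=0\}$, and
\[
|w-w(0)-\nabla w(0)\cdot(x',y)|\le C(n,\Lambda)\vartheta^2\le\tfrac12\vartheta^{1+\alpha}
\quad\text{in }Q_\vartheta^+,
\]
if $\vartheta=\vartheta(n,\Lambda,\alpha)$ is small. As $\mathcal Bw(0)=0$, the function
$\ell_k+\eps_k(w(0)+\nabla w(0)\cdot(x',y))$ becomes compatible after a change of size $o(\eps_k)$ in
the coefficient of $y$. For $k$ large this is a contradiction.
\end{proof}

\subsection{Conclusion}

We use the Schauder estimates for oblique problems in the following form
\cite[Chapter IV]{LSU68}. Let $j\ge2$. Suppose that a $C^{2,\alpha}$ function solves a uniformly
parabolic linear equation in $Q_1^+$, with coefficients in $C^{j-2,\alpha}$. Suppose that it satisfies
a uniformly oblique condition on $\{y=0\}$, with coefficients and datum in $C^{j-1,\alpha}$. Then it
belongs to $C^{j,\alpha}(Q_{1/2}^+)$, with a bound in terms of these norms and its supremum.

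\begin{proof}[Proof of Theorem \ref{thm:1}]
The statement is local. By Lemma \ref{lem:time} we may assume, after shrinking $U$ and extending
$\psi$, that $\psi$ is $\Lip$. By Corollary \ref{cor:flat}(iii) we may assume that $u$ is a viscosity
solution. It suffices to prove that $\Psi$ is $C^{k+1,\alpha}$ up to $\{y=0\}$.

\step{Step 1: $k=0$.}
The hodograph transform of $h(z)(\nu\cdot x)_+$ is compatible at $z$. So, by Corollary
\ref{cor:flat}(i), the first hypothesis of Lemma \ref{lem:iof} holds with $\eps=\delta$ at all small
scales, uniformly for $z$ in a compact set. We start at a scale so small that the rescaled datum
satisfies $|h-h(0)|\le\delta^2r^\alpha$ in $Q_r$ for all $r\le1$. Then we can iterate the lemma with
$\eps_j=\delta\vartheta^{j\alpha}$. We obtain affine functions $\ell_z$, compatible at $z$, such that
\[
|\Psi-\ell_z|\le Cr^{1+\alpha}\quad\text{in }Q_r^+(z).
\]
Interior estimates for $\Psi-\ell_z$ at scale $y$ show that $\Psi$ is $C^{1,\alpha}$ up to $\{y=0\}$,
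and that $|D^2\Psi|\le Cy^{\alpha-1}$. In particular, \eqref{eq:hod} and \eqref{eq:P} hold classically.

\step{Step 2: $k=1$.}
Step 1 now applies with the exponent $\gamma=(1+\alpha)/2$. Take $z=0$, $p=\nabla\ell_0$ and
$h_0=h(0)$, and let
\[
w=\Psi-\ell_0+\frac{p_n}{h_0}\,y\,\nabla'h(0)\cdot x'-c_0t,
\]
where $c_0$ is chosen so that $\mathcal Lw=\mathcal L\Psi$. Since $|\nabla\Psi-p|\le Cr^\gamma$ in
$Q_r^+$ and $2\gamma=1+\alpha$, Taylor expansion in \eqref{eq:hod} gives
\[
|\mathcal Lw|\le Cr^\gamma y^{\gamma-1}\ \text{ in }Q_r^+,\qquad
|\mathcal Bw|\le Cr^{1+\alpha}\ \text{ on }Q_r^+\cap\{y=0\}.
\]
Let $Z_r\subset Q_r^+$ be a half-cylinder of radius $cr$ in the variables in which $\mathcal L$ is the
heat operator. Let $H_r$ solve \eqref{eq:lin} in $Z_r$, with $H_r=w$ on the rest of the parabolic
boundary. The barrier
\[
Cr^\gamma(r^{1+\gamma}-y^{1+\gamma})+Cr^{1+\alpha}(r-y)
\]
shows that $|w-H_r|\le Cr^{2+\alpha}$ in $Z_r$.

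Let $e(r)$ be the distance in $L^\infty(Z_r)$ from $w$ to the polynomial solutions of \eqref{eq:lin} of
parabolic degree at most two. By reflection and interior estimates for $H_r$, we have
$e(\vartheta r)\le C\vartheta^3e(r)+Cr^{2+\alpha}$ for $\vartheta\le1/2$. Hence $e(r)\le Cr^{2+\alpha}$.
Thus, at every boundary point, $\Psi$ differs from a polynomial of parabolic degree two by
$O(r^{2+\alpha})$, with locally uniform constants. Since $a(\nabla\Psi)\in C^{0,\alpha}$, interior
Schauder estimates at scale $y$ for these differences give $\Psi\in C^{2,\alpha}$ up to $\{y=0\}$.

\step{Step 3: $k\ge2$.}
By induction, $\Psi\in C^{k,\alpha}$. The difference quotients of $\Psi$ in the $x'$ directions are
bounded. They solve linear equations with coefficients bounded in $C^{k-2,\alpha}$, and oblique
conditions with coefficients and data bounded in $C^{k-1,\alpha}$. Hence
$\nabla'\Psi\in C^{k,\alpha}$. Now \eqref{eq:hod} is a linear equation with coefficients in
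$C^{k-1,\alpha}$, together with a condition which prescribes $\Psi_y$ on $\{y=0\}$ as a function in
$C^{k,\alpha}$. Therefore $\Psi\in C^{k+1,\alpha}$.
\end{proof}

\section{Application to caloric measure}\label{sec:appl}

\subsection{Data with vanishing mean oscillation}

In Step 3 below we estimate $\beta$ through an extension of $\psi$ built from the solution. This idea
comes from \cite{BHMN25}, where the level sets of the Green function are used.

\begin{proposition}\label{prop:vmo}
Let $\psi$ be $\Lip$, and let $u$ be a weak solution in $U$ with
$\log h\in\mathrm{VMO}_\loc(U')$. Then $\nabla'\psi\in\mathrm{VMO}_\loc(U')$, and \eqref{eq:vca} holds
locally uniformly in $U'$.
\end{proposition}

\begin{proof}
\step{Step 1.}
Let $u_k\to v=(\nu\cdot x)_+$ be any convergent blow-up sequence as in Proposition \ref{prop:blow}.
The graphs $\psi_k$ converge locally uniformly to a linear function of $x'$. By \eqref{eq:limits},
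\[
\int|\nu_k-\nu|^2\eta\,d\sigma_k=2\int\eta\,d\sigma_k+2\int_{\Omega_k}\partial_\nu\eta\to0,
\qquad\int E[u_k]\eta\to\cD[v](\eta)=0 .
\]
Since $z_k$ and $r_k$ are arbitrary, we obtain $\nabla'\psi\in\mathrm{VMO}_\loc(U')$ and the first
limit in \eqref{eq:vca}.

Now set $b(z,y)=y|D^2u(z;y)|/m(z,y)$. By Lemma \ref{lem:growth}, $b\le C$ and $E\ge c\,b^2m^3/y$. Let
$\eps>0$. For every sufficiently small cube $Q=Q_r(z_0)$ with center in a given compact set, and with
$m_Q=m(z_0,r)$, we then have
\begin{equation}\label{eq:weighted}
\int_Q\int_0^rb^2\,m(z,y)^3\,\frac{dy}{y}\,dz\le\eps\,m_Q^3|Q|,\qquad
\fint_Q|\log h-\log m_Q|\le\frac12 .
\end{equation}

\step{Step 2.}
We remove the weight by a stopping time argument. Subdivide $Q$ dyadically into parabolic cubes. Let
$Q^j$, of radius $r_j$, be the maximal ones with $\log m_{Q^j}<\log m_Q-1$. By \eqref{eq:weighted},
$\sum_j|Q^j|\le|Q|/2$. On the set
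\[
\big(Q\times(0,r]\big)\setminus\bigcup_j\big(Q^j\times(0,r_j]\big)
\]
we have $m(z,y)\ge c\,m_Q$, by \eqref{eq:adm}. So the integral of $b^2/y$ over this set is at most
$C\eps|Q|$. Repeating the construction in each $Q^j$ and summing a geometric series, we get
\begin{equation}\label{eq:unweighted}
\int_Q\int_0^rb^2\,\frac{dy}{y}\,dz\le C\eps|Q|.
\end{equation}

\step{Step 3.}
By Corollary \ref{cor:flat}(ii), the function $S=x_n-u/\partial_nu$ is well defined in $\Omega$ near
$\Gamma$. It satisfies
\[
S(z;y)\to\psi(z)\ \text{ as }y\to0,\qquad
|\partial_nS|=\frac{u|\partial_{nn}u|}{(\partial_nu)^2}\le Cb .
\]
Fix a small cube $Q_s(z_0)$, and put
\[
H=\psi(z_0)+4nLs,\qquad B^2=\fint_{Q_{2s}(z_0)}\frac1s\int_0^{7nLs}b^2\,dy\,dz\le C.
\]
Integrating $\partial_nS$ along vertical lines, we find
\[
\fint_{Q_s(z_0)}|\psi(x',t)-S(x',H,t)|^2\,dx'\,dt\le Cs^2B^2 .
\]
In the region $\{z\in Q_{2s}(z_0),\ |x_n-H|<s\}$ we have $s<d<7nLs$. Interior estimates for the caloric
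function $D^2u$ give, for $x_n=H$ and $z\in Q_s(z_0)$,
\[
s|D^2u|+s^2|D^3u|\le C\,m(z_0,s)B .
\]
Since $u_t=\Delta u$, it follows that $|D^2S|+|S_t|\le CB/s$ at those points. So, in $Q_s(z_0)$, the
function $S(x',H,t)$ is within $CsB$ of an affine function of $x'$. We conclude that
$\beta(z_0,s)\le CB$. By Fubini's theorem,
\[
\int_{Q_r(z)}\int_0^r\beta^2\,\frac{ds}{s}\,d\tilde z
\le C\int_{Q_{3r}(z)}\int_0^{7nLr}b^2\,\frac{dy}{y}\,d\tilde z,
\]
and \eqref{eq:unweighted}, applied to $Q_{7nLr}(z)$, gives the second limit in \eqref{eq:vca}.
\end{proof}

\subsection{The Poisson kernel}

Let $G$ be the Green function of the $\Lip$ graph domain $\Omega$ with pole at $(x_0,t_0)$, as a function
of the adjoint variables, and extend it by zero. In $\{t<t_0\}$ it is continuous, it is positive in
$\Omega$, and it satisfies the Riesz formula (see \cite{HLN04,BHMN25})
\[
\int G\,(\Delta\eta-\eta_t)\,dx\,dt=\int_\Gamma\eta\,d\omega
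\qquad\text{for all }\eta\in C_c^\infty(\{t<t_0\}).
\]

\begin{proof}[Proof of Theorem \ref{thm:3}]
By the Riesz formula, $u(x,t)=G(x,-t)$ is a weak solution of \eqref{eq:P} in
$U=\{(x,t):(x',-t)\in U'\}$, with graph $\psi(x',-t)$ and datum $h(x',-t)$. The regularity hypotheses on
$\psi$ and $h$, and all the conclusions, are invariant under time reversal. Hence (i) follows from
Theorem \ref{thm:1}, and (ii) from Proposition \ref{prop:vmo}.
\end{proof}

\end{document}
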